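\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HG}{{\hat G}}
\newcommand{\HB}{{\hat B}}
\newcommand{\HU}{{\hat U}}
\newcommand{\HH}{{\hat H}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\OO}{\mathcal O}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Shvfg}{\mathrm{Shv}^{\mathrm{unip}}_{\mathrm{f.g.}}}
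\newcommand{\Shvu}{\mathrm{Shv}^{\widehat{\mathrm{unip}}}}
\newcommand{\cind}{\operatorname{c-ind}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sing}{Sing}

\title{The unipotent categorical Langlands correspondence modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an unramified reductive group over a non-archimedean local field of residue characteristic $p$, and let $\ell\neq p$ be a prime greater than the Coxeter number of $G$ (other than $19$ in type $E_7$ and $31$ in type $E_8$). We prove the unipotent part of the categorical local Langlands conjecture for $G$ with coefficients in $\overline{\mathbb F}_\ell$. More precisely, we show that Zhu's embedding of unipotent sheaves on the stack of $G$-isocrystals into coherent sheaves on the moduli stack of Langlands parameters is an equivalence, and that it matches compact objects with complexes of nilpotent singular support. The prime $\ell$ is not assumed to be banal. As an application, we describe the coherent sheaves on every connected component of the moduli stack, for an arbitrary quasi-split group and under similar conditions on $\ell$, in terms of unipotent sheaves for a smaller group.
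\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $F$ be a non-archimedean local field whose residue field has characteristic $p$ and cardinality $q$. Fix a quasi-split connected reductive group $G$ over $F$ and a prime $\ell\neq p$. The Langlands parameters of $G$ are the points of an algebraic stack, constructed over $\mathbb Z[\frac1p]$ by Dat, Helm, Kurinczuk and Moss \cite{DHKM}; see also \cite{Zh1} and \cite{FS}. The purpose of working integrally is to account for congruences between representations. For instance, when $G=\mathrm{GL}_n$, the functions on this stack form the integral Bernstein center \cite{HM}.

The categorical local Langlands conjecture extends this picture from functions to sheaves. It predicts that coherent complexes on the stack of parameters are equivalent to sheaves on the stack $\Isoc_G$ of $G$-isocrystals \cite[Conj.~4.6.4]{Zh1}, or on the stack $\mathrm{Bun}_G$ of bundles on the Fargues--Fontaine curve \cite[Conj.~X.1.4]{FS}. Both categories of sheaves are glued from the categories of smooth representations of the groups $G_b(F)$, for $b$ in the Kottwitz set $B(G)$.

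For unramified $G$ and coefficients in $\overline{\mathbb Q}_\ell$, Zhu has proved the tame part of this conjecture \cite{Zh2}. Congruences, however, only become visible with coefficients in $k:=\overline{\mathbb F}_\ell$. There he constructs a \emph{fully faithful} functor on the unipotent part. This embedding already has several applications (\cite{Ya}, \cite{YZ}, \cite{SY}), but it leaves open which coherent sheaves come from representation theory.

The difficulty is specific to positive characteristic. In characteristic zero, whether a family of sheaves generates the coherent category of a quotient stack is essentially a local question, which the theory of singular support answers \cite{AG}. In characteristic $\ell$, stabilizers may have cohomology in infinitely many degrees, and local information is not enough. The regular representation of $\mathbb Z/\ell$, for example, has full support on the classifying stack of this group but does not generate the trivial representation. The stabilizers of Langlands parameters often contain unipotent subgroups, so this phenomenon does not go away when $\ell$ is large.

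In this paper we overcome this difficulty and show that Zhu's functor is an equivalence.

\subsection{The correspondence modulo $\ell$}
Assume that $G$ is unramified. Let $\HG$ be its dual group over $k$, and let $h$ be the largest Coxeter number of its simple factors (with $h=1$ for a torus). We write $\Loc$ for the moduli stack over $k$ of tame parameters for which inertia acts unipotently. Inside the category $\Coh(\Loc)$ of bounded coherent complexes lies the subcategory $\Coh_\Nilp(\Loc)$ of those with nilpotent singular support.

On the other side, Zhu defines a category $\Shvu(\Isoc_G)$ of unipotent $k$-sheaves on $\Isoc_G$, and a subcategory $\Shvfg(\Isoc_G)$ of finitely generated ones. The latter contains the category $\Shvu(\Isoc_G)^\omega$ of compact objects, and is in general larger when $\ell$ is not banal. His functor $\LL$, which we recall in Section~\ref{sec:corr}, is defined under the hypothesis
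\begin{equation}\label{eq:H}
\ell>h,\ \text{ and }\ \ell\neq19\ (\text{resp. }\ell\neq 31)\text{ if $G$ has a factor of type $E_7$ (resp. $E_8$)}.
\end{equation}
Our main result needs no further assumption. In particular, $q$ may have any order modulo $\ell$, and the center of $G$ may be disconnected.

\begin{thm}\label{thm:main}
Let $G$ be unramified, and assume \eqref{eq:H}.
\begin{enumerate}
\item The functor $\LL$ is an equivalence
$$\Shvfg(\Isoc_G)\xrightarrow{\ \sim\ }\Coh(\Loc).$$
\item It restricts to an equivalence
$$\Shvu(\Isoc_G)^\omega\xrightarrow{\ \sim\ }\Coh_\Nilp(\Loc).$$
\end{enumerate}
\end{thm}

These are the unipotent parts of the two forms of the conjecture for modular coefficients, as stated in \cite[\S1.2]{Zh2}. One consequence is that $\Coh_\Nilp(\Loc)$ has a semi-orthogonal decomposition indexed by $B(G)$, whose pieces are the categories of compact complexes of unipotent $k$-representations of the groups $G_b(F)$.

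By \cite{GHILZ}, sheaves with torsion coefficients on $\Isoc_G$ and on $\mathrm{Bun}_G$ form equivalent categories, so the theorem may also be read on $\mathrm{Bun}_G$. We do not prove that the resulting equivalence respects the spectral action of \cite{FS}, and we do not treat coefficients in $\mathbb Z_\ell$.

\subsection{Coherent sheaves on the space of parameters}
Theorem \ref{thm:main} rests on two results about $\Loc$ alone. Let $\St$ be the Steinberg stack of $\HG$, and let
$$\Ch:\Coh(\St)\longrightarrow\Coh(\Loc)$$
be the spectral Deligne--Lusztig induction functor, whose definition is given in Subsection~\ref{sub:stacks}. We say that a family of objects \emph{generates} a category if no proper thick subcategory contains it. The following is proved in Section~\ref{sec:gen}.

\begin{thm}\label{thm:gen}
If $\ell>h$, the image of $\Ch$ generates $\Coh(\Loc)$.
\end{thm}

The proof uses Koszul duality to pass to sheaves on the space of triples $(\Phi,\sigma,v)$, where $\Phi$ and $\sigma$ are the images of Frobenius and of a generator of tame inertia, and $v\in\Lie\HG$. The crucial step is to reduce, equivariantly, to the locus where $v$ commutes with $\sigma$. The equations of this locus are partial derivatives of a potential, and we need their Koszul complex to split. The usual splitting is an exponential, whose denominators can be as large as $(\dim\HG)!$. We obtain one without denominators from identity \eqref{eq:key} below. Once $v$ commutes with $\sigma$, the two can be placed in a common Borel subgroup, and this brings us to the Steinberg stack.

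The second result, proved in Section~\ref{sec:nilp}, characterizes nilpotent singular support in categorical terms.

\begin{thm}\label{thm:nilp}
Assume $\ell>h$. For $\CF\in\Coh(\Loc)$ the following are equivalent:
\begin{enumerate}
\item $\CF$ has nilpotent singular support.
\item For every $\CG\in\Coh(\Loc)$, we have $\Ext^n(\CG,\CF)=0$ for $n\gg0$.
\item We have $\Ext^n(\CF,\CF)=0$ for $n\gg0$.
\end{enumerate}
\end{thm}

\subsection{The other connected components}
It is shown in \cite{DHKM} that each connected component of the space of parameters comes from the principal component of a smaller group. Combining this with Theorem~\ref{thm:main}, we obtain a description of the whole spectral side of the conjecture, including wildly ramified parameters.

\begin{cor}\label{cor:all}
Let $G$ be any quasi-split group over $F$. Assume that $\ell>h+1$ and that $\ell$ does not divide the ramification index of the splitting field of $G$. Let $\mathcal Y$ be a connected component of the stack of Langlands parameters of $G$ over $k$. Then there are an unramified group $H$ over $F$, a finite group $\Gamma$ acting on $\Shvfg(\Isoc_H)$, and an equivalence of $\Coh(\mathcal Y)$ with the category of $\Gamma$-equivariant objects of $\Shvfg(\Isoc_H)$. A complex has nilpotent singular support if and only if the underlying sheaf on $\Isoc_H$ is compact.
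\end{cor}

The action of $\Gamma$ is transported from the spectral side. The group $\Gamma$ is trivial when the prime-to-$\ell$ inertia has connected centralizer in $\HG$.

\subsection{Relation to recent work}
The construction of $\LL$ and its full faithfulness are due to Zhu \cite{Zh2}, and depend on the modular form of Bezrukavnikov's equivalence established by Bezrukavnikov and Riche \cite{BR}. We use these results as they stand. In characteristic zero, the analogue of Theorem~\ref{thm:gen} is part of \cite{Zh2}. It goes back to Ben-Zvi, Nadler and Preygel \cite{BNP}, who rely on \cite{AG}; see also \cite{BCHN}. Modulo $\ell$, it is shown in \cite[Thm.~5.4]{Zh2} that the image of $\LL$ is stable under tensoring with perfect complexes, and contains them when the center of $G$ is connected.

Several of our tools are adapted from earlier work. The functor $\Theta$ of Section~\ref{sec:gen} is one direction of the Koszul duality of Isik \cite{Is}. Proposition~\ref{prop:commute} is an equivariant refinement of the classical fact that the partial derivatives of a potential act trivially on its matrix factorizations (see \cite{Dy}). The logarithm of Section~\ref{sec:space} is that of Bardsley and Richardson \cite{BaR}. Good filtrations were first applied to the space of parameters by Fargues and Scholze \cite[\S VIII.5]{FS}, and Lemma~\ref{lem:finite} is close in spirit to \cite{SvdK}.

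\section{The space of unipotent parameters}\label{sec:space}

Throughout Sections \ref{sec:space} to \ref{sec:nilp}, we assume that $G$ is unramified and that $\ell>h$. Frobenius acts on $\HG$ by a pinned automorphism $\theta$ of finite order. We denote by $\HB$ the Borel subgroup of the pinning, by $\HU$ its unipotent radical, and by $\fg$, $\fb$, $\fu$ the Lie algebras.

Since $\ell>h$, the prime $\ell$ is very good for $\HG$ and does not divide the order of the Weyl group. The isogeny $\HG\to\HG_{\rm ad}\times\HG_{\rm ab}$ is \'etale, the Killing form of $\HG_{\rm ad}$ is non-degenerate, and unipotent elements have smooth centralizers (see \cite[Thm.~5.14 and its proof, Thm.~5.15]{DHKM}). We fix a non-degenerate invariant symmetric form on $\fg$. It identifies $\fg^*$ with $\fg$, and $\fu^\perp$ with $\fb$.

Fiber products, zero loci and functors are derived, unless a reduced structure is specified. We write $\IndCoh$ for the ind-completion of $\Coh$. We often use that the coherent complexes supported on a closed substack are generated by the coherent sheaves on its reduced substack.

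\subsection{Parameters and the Steinberg stack}\label{sub:stacks}
Put $X=\HG\theta\times\HG$, where $\HG\theta$ is a coset in $\HG\rtimes\langle\theta\rangle$, and let $\HG$ act on $X$ by conjugation. The scheme of tame parameters is the fiber over $1$ of
$$\mu:X\to\HG,\qquad \mu(\Phi,\sigma)=\Phi\sigma\Phi^{-1}\sigma^{-q}.$$
By \cite[Cor.~2.5]{DHKM} it is a complete intersection of dimension $\dim\HG$, so it has no derived structure. By \cite[Lemma~2.2]{DHKM}, the locus where $\sigma$ is unipotent is open and closed in it. We denote this open and closed subscheme by $Z$, so that $\Loc=[Z/\HG]$. At a $k$-point of $Z$ the element $\sigma$ has $\ell$-power order, hence $\sigma$ and $\sigma^q$ generate the same group.

Now put $X'=\HG\theta\times\HU$, and consider the derived schemes
$$Y=\{(\Phi,\sigma)\in X':\Phi\sigma\Phi^{-1}\in\HU\},\qquad
\tilde Z=\{(\Phi,\sigma)\in X':\Phi\sigma\Phi^{-1}=\sigma^q\}.$$
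The group $\HB\times\HB$ acts on $Y$ by $(b_1,b_2)(\Phi,\sigma)=(b_1\Phi b_2^{-1},b_2\sigma b_2^{-1})$. Since $\theta$ preserves $\HB$, the quotient is the Steinberg stack
$$\St=[\HU/\HB]\times_{[\HG/\HG]}[\HU/\HB].$$
Embedding $\HB$ diagonally in $\HB\times\HB$, we get morphisms
$$\St\xleftarrow{\ r\ }[Y/\HB]\xleftarrow{\ j\ }[\tilde Z/\HB]\xrightarrow{\ \pi\ }\Loc .$$
Here $r$ is smooth, $j$ is a quasi-smooth closed immersion, and $\pi$ is proper and representable. We define $\Ch=\pi_*j^*r^*$. This functor preserves coherent complexes.

\subsection{A logarithm}
The exponential series is not available in characteristic $\ell$, but the following substitute is enough for our purposes.

\begin{lemma}\label{lem:log}
There is a $\HG$-equivariant morphism $\log:\HG\to\fg$ that takes $1$ to $0$ and whose differential at $1$ is the identity. It has the following properties.
\begin{enumerate}
\item It is \'etale at every unipotent element, and maps $\HB$ to $\fb$ and $\HU$ to $\fu$.
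\item There is a $\HG$-stable affine open neighborhood $\Omega$ of $1$ on which $\log$ is \'etale and vanishes only at $1$.
\item Let $D_c\in\operatorname{End}(\fg)$ be the differential of $\log$ at $c$, the tangent bundle of $\HG$ being trivialized by right translations. Then
\begin{equation}\label{eq:key}
D_c\big(\Ad(c)x-x\big)=[\log c,x]\qquad(c\in\HG,\ x\in\fg).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to construct $\log$ for $\HG_{\rm ab}$ and for $\HG_{\rm ad}$. On $\Gm^n$, take $(t_i)\mapsto(t_i-1)$. On an adjoint group, take the orthogonal projection of $\Ad(g)-1$ onto $\operatorname{ad}(\fg)$ for the trace form of $\operatorname{End}(\fg)$.

The \'etale locus is open and $\HG$-stable, and $1$ lies in the closure of every unipotent class. This gives the first assertion of (1). The second follows from equivariance under a regular dominant cocharacter $\lambda$. Indeed, $\HB$ and $\fb$ consist of the points that have a limit under $\lambda(t)$ as $t\to0$, and $\HU$ and $\fu$ of those whose limit is $1$ or $0$.

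The union of the non-\'etale locus and of $\log^{-1}(0)\setminus\{1\}$ is closed, $\HG$-stable and disjoint from the closed orbit $\{1\}$. So some invariant function vanishes on it but not at $1$. This proves (2). For (3), differentiate the identity $\log(gcg^{-1})=\Ad(g)\log c$ at $g=1$ in the direction $x$.
\end{proof}

We use the logarithm to write our schemes as zero loci of maps to vector spaces. Define equivariant maps $x,s:X\to\fg$ by
$$x=\log(\Phi\sigma\Phi^{-1}),\qquad s=x-\log(\sigma^q).$$
Let $\bar s:X'\to\fg/\fu$ be the map induced by $s$. By Lemma \ref{lem:log} (1), it is also induced by $x$.

\begin{lemma}\label{lem:linear}
The schemes $Z$, $\tilde Z$ and $Y$ are open and closed in the zero loci of $s$, $s|_{X'}$ and $\bar s$, respectively. The morphism $j$ is induced by the projection $\fg\to\fg/\fu$.
\end{lemma}

\begin{proof}
The diagonal $\HG\to\HG\times_\fg\HG$ is a closed immersion, and it is open near the unipotent elements because $\log$ is \'etale there. The first two claims follow by base change along $(\Phi,\sigma)\mapsto(\Phi\sigma\Phi^{-1},\sigma^q)$. Similarly, $\HU$ is open and closed in $\HG\times_\fg\fu$, since both are \'etale over $\fu$ at the points of $\HU$. The third claim follows by base change along $(\Phi,\sigma)\mapsto\Phi\sigma\Phi^{-1}$. These identifications are compatible with forgetting the second coordinate $\sigma^q$, which gives the description of $j$.
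\end{proof}

\subsection{Restriction of equivariance}
We will apply the next lemma twice.

\begin{lemma}\label{lem:restrict}
Let $H\subset K$ be smooth affine algebraic groups, with $K/H$ affine. Assume that there are a representation $V$ of $H$ and an $H$-equivariant morphism $f:K/H\to V$ that vanishes and is \'etale at the base point. Let $K$ act on a quasi-smooth affine derived scheme $S$, and let $\rho:[S/H]\to[S/K]$ be the projection. Then $\Coh([S/H])$ is generated by the objects $\Lambda^iV^*\otimes\rho^*\CG$ with $\CG\in\Coh([S/K])$.
\end{lemma}

\begin{proof}
The morphism $\rho$ is smooth and affine. The fiber product of $[S/H]$ with itself over $[S/K]$ is $[(S\times K/H)/H]$. Let $p_1$ be its natural projection to $[S/H]$, and let $p_2$ be the other projection. The diagonal $\Delta$ is given by the base point of $K/H$, which is an isolated reduced zero of $f$. Hence $\Delta_*\OO$ is a direct summand of the Koszul complex of $f$, whose terms are the $p_1^*\Lambda^iV^*$.

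Let $\CF$ be a coherent sheaf on $[S/H]$. Then $\CF=p_{1*}(\Delta_*\OO\otimes p_2^*\CF)$ lies in the thick subcategory generated by the quasi-coherent sheaves
$$\Lambda^iV^*\otimes p_{1*}p_2^*\CF=\Lambda^iV^*\otimes\rho^*\rho_*\CF .$$
The sheaf $\rho_*\CF$ is the union of its coherent subsheaves. Moreover, $\Ext$ groups out of a coherent complex commute with filtered colimits of sheaves, so bounded quasi-coherent complexes embed in $\IndCoh$ compatibly with such unions. Therefore $\CF$ belongs to the localizing subcategory of $\IndCoh([S/H])$ generated by the objects in the statement. Being compact, it belongs to the thick subcategory that they generate \cite[Lemma~2.2]{Ne}.
\end{proof}

\begin{cor}\label{cor:restrict}
\begin{enumerate}
\item The category $\Coh([Y/\HB])$ is generated by $r^*\Coh(\St)$.
\item The category $\Coh([(X\times\fg^*)/\HG])$ is generated by the sheaves $W\otimes\OO$, for $W$ a finite dimensional representation of $\HG$.
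\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $K=\HB\times\HB$ and $H=\HB$. Then $K/H$ is $\HB$ with the conjugation action, and we take $f=\log:\HB\to\fb$. The factors $\Lambda^i\fb^*$ can be absorbed into $\CG$, since representations of $H$ extend to $K$.

For (2), let $A=\HG\times\HG\times\fg^*$ act on $S=X\times\fg^*$ by left translations. Take $K=A\rtimes\HG$, $H=\HG$ and $f=(\log,\log,\mathrm{id})$. Since $A$ is normal in $K$ and acts simply transitively on $S$, every $K$-equivariant coherent sheaf on $S$ has the form $W\otimes\OO$.
\end{proof}

\section{Generation by Deligne--Lusztig sheaves}\label{sec:gen}

In this section we prove Theorem \ref{thm:gen}. We first describe a way to produce coherent complexes on a zero locus, and then restrict twice the supports of the sheaves needed to generate.

\subsection{The Koszul functor}\label{sub:koszul}
Let a smooth affine group $H$ act on an affine variety $X_0$. Let $E$ be a finite dimensional representation of $H$, and $s:X_0\to E$ an equivariant morphism. Choose dual bases $(v_i)$ of $E$ and $(\xi_i)$ of $E^*$, and write $s=\sum s_iv_i$. The ring of functions on the zero locus of $s$ is the Koszul algebra $\CK=\OO(X_0)\otimes\Lambda E^*$, with $E^*$ in degree $-1$ and with differential the contraction $\iota_s$.

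Put $\mathcal S=\OO(X_0\times E^*)=\OO(X_0)\otimes\Sym E$, with $E$ in degree $2$. We view $s$ as an invariant element of $\mathcal S$ of degree $2$. A \emph{curved module} is an $H$-equivariant graded $\mathcal S$-module $N$, bounded below, with an equivariant $\mathcal S$-linear endomorphism $d$ of degree $1$ such that $d^2=-s$. To it we attach
$$\Theta(N)=\Big(\Lambda E^*\otimes N,\ \ \iota_s+\sum_i(\xi_i\wedge)\otimes v_i+d\Big),$$
with the usual sign rule. The anticommutator of the first two terms is $s$, so the differential has square zero. Left multiplication makes $\Theta(N)$ an equivariant dg $\CK$-module, and hence a quasi-coherent complex on the quotient of the zero locus by $H$. The functor $\Theta$ is exact and preserves homotopies.

Suppose that $N$ is finitely generated and killed by all the $s_i$, and take $d=0$. Then $\Theta(N)$ is the Koszul complex of $N$ for the sequence $(v_i)$. Its cohomology is therefore finitely generated over $\OO(X_0)$, and is supported on the image in $X_0$ of the support of $N$. Applied to total complexes, $\Theta$ thus gives an exact functor from the bounded derived category of such modules to coherent complexes.

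In particular, let $\CF$ be an equivariant coherent sheaf on $X_0$ killed by the $s_i$. The inclusion of $\Lambda^{\dim E}E^*\otimes\CF$ is a quasi-isomorphism of dg $\CK$-modules
\begin{equation}\label{eq:free}
\CF\otimes\det E^*[\dim E]\xrightarrow{\ \sim\ }\Theta(\CF\otimes\Sym E).
\end{equation}

We will need the following criterion for acyclicity.

\begin{lemma}\label{lem:acyclic}
Let $K=K_0\oplus\dots\oplus K_n$ be a curved module, where the $K_i$ are equivariant graded submodules. Assume that $d=\delta+\delta'$, with $\delta K_i\subset K_{i-1}$ and $\delta'K_i\subset\bigoplus_{m\geq i}K_m$, and that $(K_\bullet,\delta)$ is an exact complex. Then $\Theta(K)$ is acyclic.
\end{lemma}

\begin{proof}
Put $F_i=\delta K_{i+1}\oplus K_{i+1}\oplus\dots\oplus K_n$, so that $F_0=K$ and $F_n=0$. Each $F_i$ is stable under $d$, because $d\delta m=-sm-d\delta'm$ for $m\in K_{i+1}$.

The quotient $F_{i-1}/F_i$ is the direct sum of $Q=K_i/\delta K_{i+1}$ and $\delta K_i$, and $\delta$ maps $Q$ isomorphically onto $\delta K_i$. So $d$ is injective on $Q$, and $F_{i-1}/F_i=Q\oplus dQ$. The map that is zero on $Q$ and inverse to $d$ on $dQ$ is then a contracting homotopy. Hence each $\Theta(F_{i-1}/F_i)$ is acyclic, and so is $\Theta(K)$.
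\end{proof}

\subsection{Reduction to commuting pairs}
We now take $X_0=X$, $H=\HG$ and $E=\fg$, with $s$ as in Lemma~\ref{lem:linear}. By that lemma, a coherent complex on the zero locus of $s$ that is supported on $Z$ is the same as a coherent complex on $Z$. Consider the reduced closed subscheme
$$\Sigma=\{(\Phi,\sigma,v)\in Z\times\fg^*:\ \Ad(\sigma)v=v\}.$$
Graded equivariant modules on $\Sigma$ are sheaves on $[\Sigma/\HG\times\Gm]$, where $\Gm$ rescales $v$. So we have an exact functor
$$\Theta:\Coh([\Sigma/\HG\times\Gm])\longrightarrow\Coh(\Loc).$$

\begin{prop}\label{prop:commute}
The image of this functor generates $\Coh(\Loc)$.
\end{prop}

\begin{proof}
Let $\CF$ be an equivariant coherent sheaf on $Z_{\rm red}$, and put $N=\CF\otimes\Sym\fg$. By \eqref{eq:free}, the objects $\Theta(N)$ generate $\Coh(\Loc)$. It is thus enough to show that $\Theta(N)$ lies in the thick subcategory generated by the image.

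Let $\Omega$ be as in Lemma \ref{lem:log}, and write $\log c=\sum y_i(c)v_i$ for $c\in\Omega$. The Koszul complex $(\Lambda\fg^*\otimes\OO(\Omega),\iota_y)$ is a resolution of the residue field at $1$. Consider the equivariant morphism
$$a:X\times\Omega\to X,\qquad a(\Phi,\sigma,c)=(c\Phi,\sigma).$$
We have $a^*x=\Ad(c)x$, so identity \eqref{eq:key} gives
\begin{equation}\label{eq:difference}
a^*s-s=\sum_iy_i\eta_i,\qquad\text{where }\ \eta_i=D_c^{-1}[v_i,x]\in\OO(X\times\Omega)\otimes\fg .
\end{equation}
The element $\eta=\sum\xi_i\otimes\eta_i$ is $\HG$-invariant.

Now $N\otimes\OO(\Omega)$ is a graded module over $\OO(X\times\Omega)\otimes\Sym\fg$, and is killed by $s$. Define
$$C=\Lambda\fg^*\otimes\Lambda\fg^*\otimes N\otimes\OO(\Omega),\qquad d=\iota_y^{(1)}+\iota_y^{(2)}-\eta^{(2)} .$$
Here both copies of $\fg^*$ are in degree $-1$, the superscript indicates the exterior factor on which an operator acts, and $\eta$ acts by multiplication. By \eqref{eq:difference} we have $d^2=-\sum y_i\eta_i=-a^*s$. Therefore $C$ is a curved module, if we let $\OO(X)$ act on it \emph{through} $a^*$.

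Evaluate at $c=1$, and project either the first or the second exterior factor onto $\Lambda^0$. Since $a(\Phi,\sigma,1)=(\Phi,\sigma)$, we get two surjections of curved modules
$$C\to C_1=(\Lambda\fg^*\otimes N,\,-\eta|_{c=1}),\qquad C\to C_2=(\Lambda\fg^*\otimes N,\,0).$$
For $m=1,2$, grade the kernel of $C\to C_m$ by the degree in the $m$-th exterior factor. The operator $\delta=\iota_y^{(m)}$ lowers this degree by one and is exact on the kernel, while the other terms of $d$ preserve or raise it. So Lemma~\ref{lem:acyclic} applies, and
$$\Theta(C_1)\simeq\Theta(C)\simeq\Theta(C_2)=\bigoplus_i\Lambda^i\fg^*\otimes\Theta(N)[i].$$
In particular $\Theta(N)$ is a direct summand of $\Theta(C_1)$.

On the other hand, $C_1$ is the total complex of the Koszul complex of $N$ for the functions $\eta_i|_{c=1}=[v_i,x]$ on $X\times\fg^*$. The cohomology modules of this Koszul complex are finitely generated, and are supported at points $(\Phi,\sigma,v)$ of $Z\times\fg^*$ where $v$ vanishes on $[\fg,x]$, that is, where $[x,v]=0$. At such a point $x=\log(\sigma^q)$. Applying \eqref{eq:key} to the unipotent element $c=\sigma^q$, we get $\Ad(\sigma^q)v=v$, hence $\Ad(\sigma)v=v$. So these modules are supported on $\Sigma$, and are finite extensions of sheaves on $[\Sigma/\HG\times\Gm]$. The proposition follows.
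\end{proof}

\subsection{Reduction to a Borel subgroup}
Let $\Sigma'\subset\Sigma$ be the reduced closed subscheme where $\sigma\in\HU$ and $v\in\fb$. It comes with a proper morphism
$$\rho:[\Sigma'/\HB\times\Gm]\longrightarrow[\Sigma/\HG\times\Gm].$$

\begin{prop}\label{prop:borel}
The image of $\rho_*$ generates $\Coh([\Sigma/\HG\times\Gm])$.
\end{prop}

\begin{proof}
Number the unipotent classes $O_1,\dots,O_m$ so that each union $O_1\cup\dots\cup O_i$ is closed. Let $\mathcal Z_{\leq i}$, resp.\ $\mathcal Z_i$, be the reduced substack of $[\Sigma/\HG\times\Gm]$ where $\sigma$ lies in this union, resp.\ in $O_i$. Let $\mathcal Z'_{\leq i}$ and $\mathcal Z'_i$ be their reduced preimages under $\rho$. We prove by induction that $\Coh(\mathcal Z_{\leq i})$ is generated by $\rho_*\Coh(\mathcal Z'_{\leq i})$.

The category $\Coh(\mathcal Z_i)$ is the Verdier quotient of $\Coh(\mathcal Z_{\leq i})$ by the complexes supported on $\mathcal Z_{\leq i-1}$, and coherent sheaves on $\mathcal Z'_i$ extend to $\mathcal Z'_{\leq i}$. So it suffices to prove that $\Coh(\mathcal Z_i)$ is generated by $\rho_*\Coh(\mathcal Z'_i)$.

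Pick $u\in O_i$, with centralizer $\HG_u$. By the Borel--Tits theorem \cite{BT}, there is a parabolic subgroup $P$ that contains $\HG_u$ and whose unipotent radical $U_P$ contains $u$. After conjugating $u$, we may assume that $P\supset\HB$. Put $L=P/U_P$, with Lie algebra $\fl$ and Borel subgroup $B_L=\HB/U_P$.

We have $\mathcal Z_i=[\Sigma_u/\HG_u\times\Gm]$, where $\Sigma_u\subset\Sigma$ is the reduced locus $\sigma=u$. Since $\HG_u$ is smooth, on $\Sigma_u$ we have $v\in\Lie\HG_u\subset\Lie P$. Projecting $v$ to $\fl$ thus defines a morphism
$$f:\mathcal Z_i\to[\fl/L\times\Gm].$$
Let $\gamma:[\Lie B_L/B_L\times\Gm]\to[\fl/L\times\Gm]$ be the Grothendieck--Springer morphism. It is proper, its source and target are smooth, and its generic degree is the order of the Weyl group of $L$. Hence $\mathcal A=\gamma_*\OO$ is a perfect complex whose rank is invertible in $k$. The composition $\OO\to\mathcal A\otimes\mathcal A^\vee\to\OO$ is multiplication by this rank, so $\OO$ is a direct summand of $\mathcal A\otimes\mathcal A^\vee$.

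Let $\gamma':\mathcal W\to\mathcal Z_i$ be the base change of $\gamma$ along $f$. By base change and the projection formula, any $\CF\in\Coh(\mathcal Z_i)$ is a direct summand of
$$\CF\otimes f^*(\mathcal A\otimes\mathcal A^\vee)=\gamma'_*\gamma'^*(\CF\otimes f^*\mathcal A^\vee).$$
The complex $\gamma'^*(\CF\otimes f^*\mathcal A^\vee)$ is coherent, because $\gamma'$ is quasi-smooth. So $\CF$ lies in the thick subcategory generated by direct images of coherent sheaves on $\mathcal W_{\rm red}$.

Finally, $\mathcal W_{\rm red}$ classifies points of $\Sigma_u$ together with a Borel subgroup $B'\subset P$ such that $v\in\Lie B'$. The unipotent radical of any such $B'$ contains $U_P$, and therefore $u$. Thus $\mathcal W_{\rm red}$ is a closed substack of $\mathcal Z'_i$, and we are done.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Propositions \ref{prop:commute} and \ref{prop:borel}, the category $\Coh(\Loc)$ is generated by the objects $\Theta(\rho_*N)$, where $N$ is a finitely generated graded $\HB$-equivariant module over $\OO(\Sigma')$.

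The functor $\rho_*$ is the derived induction $R\Ind_\HB^\HG$, and it commutes with $\Theta$. To see this, truncate the bar resolution of the trivial $\HB$-module in degree $\dim\HG/\HB$. We get a finite resolution $I^\bullet$ such that $M\otimes I^n$ is acyclic for induction, for all $n$ and all $\HB$-modules $M$. The tensor identity then gives an isomorphism of dg modules
$$\Theta\big(\Ind_\HB^\HG(N\otimes I^\bullet)\big)=\Ind_\HB^\HG\big(\Theta(N)\otimes I^\bullet\big).$$
Here $\Theta(N)$ is a $\HB$-equivariant dg module over the Koszul algebra $\tilde\CK=\OO(X')\otimes\Lambda\fg^*$ of $s|_{X'}$. It is supported on $\tilde Z$, so by Lemma~\ref{lem:linear} it defines an object of $\Coh([\tilde Z/\HB])$. We have just shown that $\Theta(\rho_*N)=\pi_*\Theta(N)$.

Since $v\in\fb=\fu^\perp$ on $\Sigma'$, the subspace $\fu\subset\Sym\fg$ acts by zero on $N$. We may therefore apply the construction of Subsection~\ref{sub:koszul} to $N$ a second time, now with $X_0=X'$, $H=\HB$ and the map $\bar s:X'\to\fg/\fu$. We obtain a dg module $\Theta'(N)$ over the subalgebra $\CK'=\OO(X')\otimes\Lambda(\fg/\fu)^*$ of $\tilde\CK$. By Lemma~\ref{lem:linear}, it defines an object of $\Coh([Y/\HB])$. Comparing the differentials, we find
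$$\Theta(N)=\tilde\CK\otimes_{\CK'}\Theta'(N).$$
This tensor product is derived, because $\tilde\CK$ has a finite filtration by free $\CK'$-modules. Hence $\Theta(N)=j^*\Theta'(N)$, and
$$\Theta(\rho_*N)=\pi_*j^*\Theta'(N).$$
By Corollary \ref{cor:restrict} (1), $\Theta'(N)$ lies in the thick subcategory generated by $r^*\Coh(\St)$. Since $\Ch=\pi_*j^*r^*$, this proves the theorem.
\end{proof}

\section{Nilpotent singular support}\label{sec:nilp}

\subsection{Cohomological operators}
The scheme $Z$ is a complete intersection in $X$, and $\mu$ identifies its normal bundle with $\fg\otimes\OO_Z$. Put $R=\OO(X\times\fg^*)=\OO(X)\otimes\Sym\fg$, with $\fg$ in degree $2$. We recall some standard facts from \cite{Gu}, \cite{AG} and \cite[\S VIII.2.2]{FS}.

For $\CF,\CG\in\Coh(\Loc)$, the sum of non-equivariant extension groups
$$M(\CG,\CF)=\bigoplus_n\Ext^n_Z(\CG,\CF)$$
is a finitely generated, graded, $\HG$-equivariant $R$-module, and $R$ acts centrally with respect to composition. The \emph{singular support} of $\CF$ is the support of $M(\CF,\CF)$. It contains the support of every $M(\CG,\CF)$, and is contained in
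$$\Sing=\{(\Phi,\sigma,v)\in Z\times\fg^*:\ v\circ d\mu=0\}.$$
The image of $d\mu$ is the sum of the images of $1-\Ad(\sigma^q)$ and of $\Ad(\Phi)-\sum_{i=0}^{q-1}\Ad(\sigma^i)$. So the condition defining $\Sing$ on $k$-points reads
\begin{equation}\label{eq:sing}
v\circ\Ad(\sigma)=v,\qquad v\circ\Ad(\Phi)=qv .
\end{equation}
An element $v\in\fg^*$ is \emph{nilpotent} if $0$ lies in the closure of its orbit, or equivalently if all homogeneous invariant polynomials of positive degree vanish at $v$. The singular support of $\CF$ is nilpotent if $v$ is nilpotent at each of its points.

The extension groups on the stack are computed by the spectral sequence
\begin{equation}\label{eq:ss}
E_2^{i,n}=H^i\big(\HG,\Ext^n_Z(\CG,\CF)\big)\ \Longrightarrow\ \Ext^{i+n}_\Loc(\CG,\CF).
\end{equation}
The next two lemmas will bound $i$ and $n$, respectively.

\subsection{Two lemmas on invariants}
\begin{lemma}\label{lem:finite}
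Let $M$ be a finitely generated $\HG$-equivariant $R$-module. Then $\bigoplus_iH^i(\HG,M)$ is a finitely generated $R^\HG$-module. In particular $H^i(\HG,M)=0$ for $i\gg0$.
\end{lemma}

\begin{proof}
The ring $R^\HG$ is finitely generated, so the complexes whose total cohomology is finitely generated over it form a thick subcategory. By Corollary~\ref{cor:restrict} (2), we may assume that $M=W\otimes R$. By induction on the weights of $W$, we may further assume that $W$ is a dual Weyl module.

The ring $\OO(\HG)$ has a good filtration as a $\HG\times\HG$-module, and tensor products of modules with good filtration have a good filtration \cite[II.4.20--21]{Ja}. Hence $\OO(\HG)$ and $\OO(\HG\theta)$ have good filtrations for the conjugation action. So does $\Sym\fg$, since $\ell$ is very good \cite[II.4.22]{Ja}. It follows that $W\otimes R$ has a good filtration, and therefore no higher cohomology. Its invariants are finitely generated over $R^\HG$ because $\HG$ is reductive.
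\end{proof}

\begin{lemma}\label{lem:null}
Let $(\Phi,\sigma,v)$ be a $k$-point of $\Sing$ with $v$ nilpotent. Then every homogeneous $f\in R^\HG$ of positive degree vanishes at $(\Phi,\sigma,v)$.
\end{lemma}

\begin{proof}
We may assume $v\neq0$. Choose a length function on the cocharacters of $\HG$ that is invariant under $\HG\rtimes\langle\theta\rangle$. By Kempf's theorem \cite[Thm.~3.4]{Ke}, the indivisible optimal cocharacters for $v$ all define the same parabolic subgroup $P$, and are permuted simply transitively by its unipotent radical $U_P$. They depend only on the line $kv$.

Let $\lambda$ be one of them, and let $g$ be $\Phi$ or $\sigma$. By \eqref{eq:sing}, $g$ preserves the line $kv$. Hence $g\lambda g^{-1}=u\lambda u^{-1}$ for some $u\in U_P$. Then $g=ug_0$ with $g_0$ commuting with $\lambda$, so $\lambda(t)g\lambda(t)^{-1}$ tends to $g_0$ as $t\to0$. Since $\lambda(t)v$ tends to $0$, we get $f(\Phi,\sigma,v)=f(\Phi_0,\sigma_0,0)=0$.
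\end{proof}

\subsection{Boundedness of extensions}
\begin{proof}[Proof of Theorem \ref{thm:nilp}]
Assume (1), and put $M=M(\CG,\CF)$. By Lemma~\ref{lem:null}, each homogeneous element of $R^\HG$ of positive degree acts nilpotently on $M$, hence on $\bigoplus_iH^i(\HG,M)$. The latter is finitely generated over $R^\HG$ by Lemma~\ref{lem:finite}. So only finitely many terms $E_2^{i,n}$ of \eqref{eq:ss} are non-zero, and (2) follows. Clearly (2) implies (3).

Assume (3), and take $\CG=\CF$, so that \eqref{eq:ss} is a spectral sequence of algebras. Let $f\in(\Sym^d\fg)^\HG$ with $d>0$, and put $z=f\cdot\mathrm{id}_\CF\in E_2^{0,2d}$. This element is central in $E_2$. If a power of $z$ survives to $E_m$, it is central there and of even degree, so its $\ell$-th power is killed by $d_m$. By Lemma~\ref{lem:finite} the spectral sequence has finitely many columns. Hence some power of $z$ is a permanent cycle, and lifts to an element of positive degree in $\Ext^*_\Loc(\CF,\CF)$. This element is nilpotent by (3), so $z$ is nilpotent. Thus $f$ vanishes on the singular support of $\CF$, which proves (1).
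\end{proof}

\section{The correspondence modulo $\ell$}\label{sec:corr}

\subsection{Sheaves on the stack of isocrystals}
Let $G$ be unramified, and assume \eqref{eq:H}. We recall what we need from \cite{Zh2}. The stack $\Isoc_G$ has strata indexed by $B(G)$, with inclusions $i_b$, and sheaves on the stratum $b$ are complexes of smooth $k$-representations of $G_b(F)$.

\begin{enumerate}
\item[(a)] A sheaf $A$ is compact if and only if the $i_b^!A$ are compact and almost all zero. The compact objects are generated by the $i_{b!}\cind_K^{G_b(F)}k$ with $K$ open and pro-$p$, and the functors $i_{b*}$ preserve them \cite[Thm.~1.2]{Zh2}.
\item[(b)] The category $\Shvfg(\Isoc_G)$ is a thick subcategory of the category of all sheaves. It is generated by objects
$$i_{b*}\cind_K^{G_b(F)}\tau,$$
where $K$ is a parahoric subgroup, and $\tau$ is a bounded complex of finite dimensional representations of its finite reductive quotient that is unipotent in the sense of \cite[Def.~4.86]{Zh2}. The objects of $\Shvfg(\Isoc_G)$ that are compact as sheaves form $\Shvu(\Isoc_G)^\omega$. See \cite[Def.~4.116, Rem.~4.117]{Zh2} for each stratum; on $\Isoc_G$ the conditions are imposed stratum by stratum.
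\end{enumerate}

Let $\mathcal H$ be the ind-completion of the category of finitely generated $k$-sheaves on $\mathrm{Iw}\backslash LG/\mathrm{Iw}$, where $LG$ is the loop group and $\mathrm{Iw}$ an Iwahori subgroup. We fix a pinning of $G$, an additive character, and a square root of $q$ in $k$.

\begin{thm}[Zhu {\cite[Thm.~5.4]{Zh2}}, using \cite{BR}]\label{thm:zhu}
There are an equivalence $\mathbb B:\mathcal H\to\IndCoh(\St)$, a functor $\Ch_{LG}:\mathcal H\to\Ind\Shvfg(\Isoc_G)$, and a fully faithful, colimit preserving functor
$$\LL:\Ind\Shvfg(\Isoc_G)\longrightarrow\IndCoh(\Loc),$$
such that $\LL\circ\Ch_{LG}\simeq\Ch\circ\,\mathbb B$.
\end{thm}

\begin{rem}
In \cite{Zh2} the parameters take values in the $C$-group, which the choice of $\sqrt q$ allows us to replace by the $L$-group. The spectral functor is defined there with $(rj)^!$ instead of $(rj)^*$. As $rj$ is a base change of the graph of Frobenius on $[\HU/\HB]$, these differ by a shift and a line bundle coming from $\St$. The remaining conventions (the order of the two Borel subgroups, and the place of the Frobenius twist) alter the correspondence by automorphisms of $\St$, and of $[\tilde Z/\HB]$ over $\Loc$. None of this changes the essential image of $\Ch$.
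\end{rem}

\subsection{The equivalence}
\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) By Theorem \ref{thm:zhu}, the essential image of $\LL$ is a localizing subcategory of $\IndCoh(\Loc)$ that contains $\Ch(\Coh(\St))$. By Theorem~\ref{thm:gen} it contains $\Coh(\Loc)$, so $\LL$ is an equivalence. We obtain (1) by passing to the compact objects of the two ind-completions.

(2) Put $\mathcal T=\Shvfg(\Isoc_G)$ and $\mathcal P=\Shvu(\Isoc_G)^\omega$. Let $\mathcal N\subset\mathcal T$ be the thick subcategory that corresponds to $\Coh_\Nilp(\Loc)$ under $\LL$. By (1) and Theorem~\ref{thm:nilp}, an object $A$ lies in $\mathcal N$ if and only if $\Ext^n(A,A)=0$ for $n\gg0$. In that case $\Ext^n(B,A)=0$ for $n\gg0$, for each $B\in\mathcal T$. We must show that $\mathcal P=\mathcal N$.

Let $A\in\mathcal P$. For $K$ open and pro-$p$ in $G_b(F)$, the complex
$$R\mathrm{Hom}\big(i_{b!}\cind_K^{G_b(F)}k,A\big)=(i_b^!A)^K$$
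is bounded, since $i_b^!A$ is compact. By (a), it follows that $R\mathrm{Hom}(A,A)$ is bounded. So $\mathcal P\subset\mathcal N$.

For the converse, let $B$ be a shift of one of the generators $i_{b*}\cind_K^{G_b(F)}\tau$ of (b). We claim that every morphism from $B$ to an object $A$ of $\mathcal N$ factors through an object of $\mathcal P$.

Let $\bar K$ be the finite reductive quotient of $K$, and let $\zeta_1,\dots,\zeta_m$ be a homogeneous system of parameters of $H^*(\bar K,k)$, of degrees $d_1,\dots,d_m>0$. Given integers $n_i\geq1$, define $\tau_0=\tau$ and
$$\tau_i=\operatorname{cone}\big(\zeta_i^{n_i}:\tau_{i-1}[-n_id_i]\to\tau_{i-1}\big).$$
Then $\tau_m$ has trivial support variety, so it is a perfect complex of $k[\bar K]$-modules \cite[Ch.~5]{Be}. Let $B_i$ be the object obtained from $B$ by replacing $\tau$ with $\tau_i$. Each $B_i$ lies in $\mathcal T$, and $B_m$ lies in $\mathcal P$ by (a).

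Suppose that $n_1,\dots,n_{i-1}$ have been chosen so that our morphism factors through $B_{i-1}$. The obstruction to factoring it through $B_i$ lies in $\Ext^{n_id_i}(B_{i-1},A)$, and this group vanishes for $n_i$ large. The claim follows by induction.

Now let $A\in\mathcal N$. A morphism $B\to A$ in the Verdier quotient $\mathcal T/\mathcal P$ is represented by a diagram $B\to A'\leftarrow A$, where $A\to A'$ has its cone in $\mathcal P$. As $\mathcal P\subset\mathcal N$, we have $A'\in\mathcal N$, so by the claim this morphism is zero. Since the objects $B$ generate $\mathcal T$, the object $A$ is zero in $\mathcal T/\mathcal P$. Hence $A\in\mathcal P$.
\end{proof}

\subsection{Arbitrary connected components}
We finally allow $G$ to be any quasi-split group. Let $W_F$ be the Weil group, and let $I_F^\ell$ be the maximal closed subgroup of inertia of pro-order prime to $\ell$.

\begin{proof}[Proof of Corollary \ref{cor:all}]
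Let $\phi$ be the restriction to $I_F^\ell$ of a parameter in $\mathcal Y$, and put $\HH=C_\HG(\phi)^\circ$. We use the following results of \cite{DHKM}. By Proposition~5.8 there, $\phi$ has an extension $\varphi$ in $\mathcal Y$ whose conjugation action on $\HH$ preserves a pinning. By Lemma~5.9 and our assumptions on $\ell$, this action is unramified and of finite order. So $\HH$ is the dual group of an unramified group $H$ over $F$.

By \cite[\S4.2 and Thm.~4.8]{DHKM}, multiplication by $\varphi$ defines a morphism from the stack $\Loc_H$ of unipotent parameters of $H$ to $\mathcal Y$. This morphism is a torsor under a subgroup $\Gamma$ of the finite group $\pi_0(C_\HG(\phi))$. By \'etale descent, $\Coh(\mathcal Y)$ is the category of $\Gamma$-equivariant objects of $\Coh(\Loc_H)$. The Coxeter number of $\HH$ is at most $h$ by \cite[Prop.~B.3]{DHKM}, and $\ell>h+1$, so $H$ satisfies \eqref{eq:H}. The first assertion now follows from Theorem~\ref{thm:main} (1).

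Singular support is local for the \'etale topology. At a parameter extending $\phi$, the fiber of the space of singularities is contained in $(\fg^*)^S=(\Lie\HH)^*$, where $S$ is the image of $I_F^\ell$ in the $L$-group, a finite group of order prime to $\ell$. In view of Theorem~\ref{thm:main} (2), it remains to check that a non-zero $v\in(\fg^*)^S$ is nilpotent for $\HG$ if and only if it is nilpotent for $\HH$.

One implication is clear. If $v$ is nilpotent for $\HG$, then $S$ acts on the set of its indivisible optimal cocharacters, for a length function invariant under the $L$-group. This set is a torsor under a connected unipotent group $U_P$. Since $S$ has order prime to $\ell$, we have $H^1(S,U_P)=1$, and so one of these cocharacters is fixed by $S$. It takes values in $\HH$ and contracts $v$ to $0$, as required.
\end{proof}

\begin{thebibliography}{GHILZ}

\bibitem[AG]{AG} D.~Arinkin and D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

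\bibitem[BaR]{BaR} P.~Bardsley and R.~W.~Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. 51 (1985).

\bibitem[BCHN]{BCHN} D.~Ben-Zvi, H.~Chen, D.~Helm and D.~Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. 235 (2024).

\bibitem[BNP]{BNP} D.~Ben-Zvi, D.~Nadler and A.~Preygel, \emph{A spectral incarnation of affine character sheaves}, Compos. Math. 153 (2017).

\bibitem[Be]{Be} D.~J.~Benson, \emph{Representations and cohomology II}, Cambridge University Press, 1991.

\bibitem[BR]{BR} R.~Bezrukavnikov and S.~Riche, \emph{On two modular geometric realizations of an affine Hecke algebra}, preprint, 2024.

\bibitem[BT]{BT} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Moduli of Langlands parameters}, arXiv:2009.06708.

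\bibitem[Dy]{Dy} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GHILZ]{GHILZ} I.~Gleason, L.~Hamann, A.~B.~Ivanov, J.~Louren\c{c}o and K.~Zou, \emph{On the schematic and analytic constructions of the local Langlands category}, arXiv:2606.02799.

\bibitem[Gu]{Gu} T.~H.~Gulliksen, \emph{A change of ring theorem with applications to Poincar\'e series and intersection multiplicity}, Math. Scand. 34 (1974).

\bibitem[HM]{HM} D.~Helm and G.~Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).

\bibitem[Is]{Is} M.~U.~Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

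\bibitem[Ke]{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Ne]{Ne} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[SY]{SY} J.~Sempliner and X.~Yang, \emph{On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[SvdK]{SvdK} V.~Srinivas and W.~van der Kallen, \emph{Finite Schur filtration dimension for modules over an algebra with Schur filtration}, Transform. Groups 14 (2009).

\bibitem[Ya]{Ya} X.~Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.

\bibitem[YZ]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\bibitem[Zh1]{Zh1} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

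\bibitem[Zh2]{Zh2} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
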